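\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}{Conjecture}

\def\dvec{\boldsymbol{d}}
\def\xvec{\boldsymbol{x}}
\def\zvec{\boldsymbol{z}}
\def\avec{\boldsymbol{a}}
\def\dmax{d_{\max}}
\def\xmax{x_{\max}}
\def\E{\operatorname{\mathbb{E}}}
\def\Var{\operatorname{Var}}
\def\Prob{\operatorname{Prob}}
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\abs#1{\lvert#1\rvert}
\def\norm#1{\lVert#1\rVert}
\def\av#1{\langle#1\rangle}
\let\eps=\varepsilon
\def\cD{\mathcal{D}}\def\cG{\mathcal{G}}\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}\def\cR{\mathcal{R}}

\title{Counting graphs with loops and given degrees\\ at every density}
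\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count symmetric 0-1 matrices with prescribed row sums, where a diagonal
entry counts once, counts twice, or is forbidden. Let $S$ be the total of the
row sums and $\dmax$ the largest of them. For any fixed $\delta>0$, we obtain
one formula, with relative error $O(\dmax/S)$, that holds whenever
$\dmax^2\le(1-\delta)S$. There is no condition of near-regularity and no lower
bound on the density. Up to complementation, this range contains the sparse
and dense ranges of Greenhill and McKay and all densities between them. Much of
it is also new for graphs without loops. For regular graphs we obtain an
asymptotic expansion to all orders that is uniform in the degree. This proves
the conjecture of Greenhill and McKay on regular graphs with loops, and a
conjecture of Isaev and McKay on regular graphs without loops.
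\end{abstract}

\section{Introduction}\label{s:intro}

Fix $D\in\{0,1,2\}$. Given a vector $\dvec=(d_1,\ldots,d_n)$ of positive
integers, write $G_D(\dvec)$ for the number of symmetric 0-1 matrices
$(a_{jk})$ with
\[
  Da_{jj}+\sum_{k\ne j}a_{jk}=d_j\qquad(1\le j\le n),
\]
where the diagonal must be zero if $D=0$. Thus $G_0$ counts simple graphs,
$G_1$ counts symmetric matrices by their ordinary row sums, and $G_2$ counts
graphs in which loops are allowed. Zero rows can be deleted, so nothing is lost
by taking $d_j\ge1$. We write $G_D(n,d)$ when every $d_j$ equals $d$. Put
\[
  S=\sum_j d_j,\qquad d=S/n,\qquad \dmax=\max_jd_j,\qquad N=n-1+D .
\]
We always assume that $S$ is even if $D\ne1$. Asymptotic statements refer to
$S\to\infty$ and are uniform in $\dvec$. We write $f\asymp g$ if $f=O(g)$ and
$g=O(f)$.

Bender and Canfield~\cite{BC} estimated $G_1(\dvec)$ for bounded degrees. The
best results known to us for $D=1,2$ are those of Greenhill and
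McKay~\cite{GM}, who gave explicit formulae in two ranges. The first is
$\dmax=o(S^{1/3})$, with relative error $O(\dmax^3/S)$. The second is
$\min\{d,n-d\}\ge n/(3a\log n)$ and $d_j-d=O(n^{1/2+\epsilon})$, with relative
error $O(n^{-b})$, where $a+b<\frac12$ and $\epsilon$ is small. They also
proposed the following.

\begin{conj}[\cite{GM}]\label{conj}
Let $\lambda=d/(n+1)$ and $c=\lambda(1-\lambda)(n+1)$. Uniformly for
$1\le d\le n$ with $nd$ even,
\[
 G_2(n,d)=\sqrt2\,\binom{n+1}{d}^{\!n}
 \bigl(\lambda^\lambda(1-\lambda)^{1-\lambda}\bigr)^{\binom{n+1}2}
 \exp\Bigl(-\frac34+\frac{3c+1}{12cn}+O(n^{-2})\Bigr).
\]
\end{conj}

More is known for $D=0$. The two ranges above come from McKay and
Wormald~\cite{MWreg,MWsparse}. Liebenau and Wormald~\cite{LW} closed the gap
between them for near-regular sequences. Barvinok and Hartigan~\cite{BH}
allowed widely varying degrees, all of order $n$. Isaev and McKay~\cite{IM}
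reached arbitrary precision when $\min\{d,n-d\}\ge n^{\sigma}$ for fixed
$\sigma>0$ and the numbers $x_j$ defined below have bounded ratios. In the
sparse direction, Gao and Wormald~\cite{GW} treated certain heavy-tailed
sequences, and Burstein and Rubin~\cite{BR} gave a procedure for generating
formulae for 0-1 matrices with $\dmax=O(S^{1/2-\sigma})$. The lack of a formula
for general irregular sequences of intermediate density was noted recently
in~\cite{Meh}.

Our formula uses the maximum-entropy model, as in~\cite{BH}. For
$\xvec\in(0,\infty)^n$ and all $j,k$, including $j=k$, define
\[
  p_{jk}=\frac{x_jx_k}{1+x_jx_k},\qquad \Lambda_{jk}=p_{jk}(1-p_{jk}).
\]
Form a random symmetric matrix with independent entries on and above the
diagonal. Let $\Prob(a_{jk}=1)=p_{jk}$ for $j<k$, and let
$\Prob(a_{jj}=1)=x_j^D/(1+x_j^D)$ if $D\ne0$, while $a_{jj}=0$ if $D=0$. Put
$Y_j=Da_{jj}+\sum_{k\ne j}a_{jk}$. We say that $\xvec$ \emph{fits} $\dvec$ if
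$\E Y_j=d_j$ for all $j$. Let
\[
  F(\zvec)=\prod_{j<k}(1+z_jz_k)\prod_jh(z_j),\qquad
  h(z)=\begin{cases}1&(D=0),\\1+z^D&(D=1,2).\end{cases}
\]
Each matrix that we wish to count has probability $\xvec^{\dvec}/F(\xvec)$.
Pretending that the $Y_j$ are independent therefore gives the estimate
\[
  \widehat G=F(\xvec)\,\xvec^{-\dvec}\prod_j\Prob(Y_j=d_j),
\]
which extends the one used in~\cite[Section~5]{GM} for regular graphs. To
describe the correction to it, put
\begin{gather*}
 \sigma_j^2=\Var Y_j,\qquad
 \bar p_j=\frac12-\frac{\E(Y_j-d_j)^3}{2\sigma_j^2},\qquad
 W=\Bigl(\frac{\Lambda_{jk}}{\sigma_j\sigma_k}\Bigr)_{j,k=1}^n,\qquad
 v_j=\sum_{k=1}^n\frac{\Lambda_{jk}(p_{jk}-\bar p_k)}{\sigma_j\sigma_k^2},\\
 \begin{split}
 Q={}&-\tfrac12\log\det(I+W)+\tfrac12\tr W-\tfrac14\tr W^2\\
 &+\frac12\sum_{j,k=1}^n
   \frac{\Lambda_{jk}(p_{jk}-\bar p_j)(p_{jk}-\bar p_k)}{\sigma_j^2\sigma_k^2}
   -\tfrac12v^{\mathsf T}(I+W)^{-1}v .
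 \end{split}
\end{gather*}
Finally, let $\gamma_0=\gamma_2=2$ and $\gamma_1=1$.

\begin{thm}\label{general}
Fix $C\ge1$. If $\xvec$ fits $\dvec$ and $\xmax=\max_jx_j\le C$, then $Q=O(1)$
and
\[
  G_D(\dvec)=\gamma_D\,\widehat G\,\exp\bigl(Q+O(\dmax/S)\bigr).
\]
For each fixed $\delta>0$ there is $C=C(\delta)$ for which such a vector
$\xvec$ exists whenever $\dmax^2\le(1-\delta)S$ and $S$ is sufficiently large.
\end{thm}

The constant $\delta$ cannot be replaced by zero. Indeed, the sequence
$(n-1,\ldots,n-1,n-3)$ has even sum and $\dmax^2<S$, but no simple graph has
these degrees. Complementing all entries replaces $d_j$ by $N-d_j$ and $x_j$ by
$1/x_j$. Allowing for this, Theorem~\ref{general} covers both ranges
of~\cite{GM}, with error terms at least as small. It also covers the sequences
of~\cite{BH}. Unlike the formulae of~\cite{GM}, it requires $\xvec$, which is
found by minimising a convex function.

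When $\dmax=o(S^{1/2})$, the correction is the same constant however irregular
the degrees are.

\begin{cor}\label{universal}
If $\dmax=o(S^{1/2})$, then
\begin{align*}
 G_D(\dvec)&=\sqrt2\,e^{1/4}\,\widehat G\,\bigl(1+O(\dmax^2/S)\bigr)
   \qquad(D=0,2),\\
 G_1(\dvec)&=\tfrac1{\sqrt2}\,e^{1/4}\,\widehat G\,
   \bigl(1+O(\dmax^2/S+S^{-1/2})\bigr).
\end{align*}
\end{cor}

For regular graphs we can expand to any order.

\begin{thm}\label{regular}
Let $D\in\{0,2\}$, $\lambda=d/N$ and $c=\lambda(1-\lambda)N$. There are
polynomials $\Pi_{D,k}$ of degree at most $k$ such that, for every fixed
$k_0\ge1$ and uniformly for $1\le d\le N-1$ with $nd$ even,
\[
 G_D(n,d)=\sqrt2\,\binom Nd^{\!n}
 \bigl(\lambda^\lambda(1-\lambda)^{1-\lambda}\bigr)^{nN/2}
 \exp\biggl(\,\sum_{k=0}^{k_0-1}\frac{\Pi_{D,k}(1/c)}{n^k}+O(n^{-k_0})\biggr).
\]
The first two are $\Pi_{D,0}=\frac14-\frac D2$ and
$\Pi_{D,1}(t)=\frac{D-1}4+\frac t{12}$. In particular, Conjecture~\ref{conj} is
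true.
\end{thm}

For $D=0$, the case $k_0=2$ is the loopless counterpart of
Conjecture~\ref{conj}, which goes back to~\cite[Conjecture~2]{MWreg}.
Expansions for $D=0$ were known for fixed $d$ by work of de
Panafieu~\cite{Pan}, and for $\min\{d,n-d\}\ge n^\sigma$ by~\cite{IM}. Isaev
and McKay conjectured that their expansion is valid for all degrees;
see~\cite[Section~2.3]{Isaev}. We deduce their conjecture in
Section~\ref{ss:IM}. For $D=1$, we show that the dense formula of~\cite{GM}
persists for all degrees.

\begin{cor}\label{regular1}
With $\lambda=d/n$, uniformly for $1\le d\le n-1$,
\begin{multline*}
 G_1(n,d)=\frac1{\sqrt2}\binom nd^{\!n}
 \bigl(\lambda^\lambda(1-\lambda)^{1-\lambda}\bigr)^{n^2/2}
 \bigl(\sqrt\lambda+\sqrt{1-\lambda}\,\bigr)^n\\
 \times\exp\biggl(\frac{n}{2n+4\sqrt{d(n-d)}}
   +O\biggl(\frac1{\sqrt{d(n-d)}}\biggr)\biggr).
\end{multline*}
\end{cor}

\subsection{The method}

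We begin with Cauchy's integral, as in~\cite{MWreg,BH,IM}, and divide out the
contributions of single vertices. This normalisation is the one behind the loop
series of Chertkov and Chernyak~\cite{CC}. We then linearise the remaining
interaction with Gaussian variables. Such Gaussian integrals were used for
regular graphs of fixed degree by Evnin and Horinouchi~\cite{EH} and
in~\cite{Pan}, and Isaev~\cite{Isaev} suggested applying them to growing
degrees.

The main obstacle is cancellation at vertices of low degree. We integrate these
vertices out before taking absolute values. We also multiply the interaction by
a complex parameter $s$, and prove that a localised form of the integral is
bounded near the segment $[0,1]$. The integral is easy to expand for small $s$,
and analytic continuation carries the expansion to $s=1$. This last step is in
the spirit of Barvinok's interpolation method~\cite{Bar}, but it uses an upper
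bound in place of a zero-free region.

Section~\ref{s:interp} sets up the interpolation. Theorem~\ref{general} and
Corollary~\ref{universal} are proved in Section~\ref{s:general}, and the
results on regular graphs in Section~\ref{s:regular}. Section~\ref{s:open}
describes what remains open.

\section{The interpolation}\label{s:interp}

In this section $\xvec$ fits $\dvec$ and $\xmax\le C$. The letter $K$ denotes a
positive constant that depends only on $C$ and may change from line to line.
The constant in $O_C(\cdot)$ also depends only on $C$. We choose $\tau>0$ small
in terms of $C$, and then $\eta\in(0,\tau]$ small in terms of $C$ and $\tau$.
The constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $C,\tau,\eta$ and
on the order of an expansion, and $S$ is large in terms of all of these.

\subsection{The integral}\label{ss:integral}

Put
\[
 X=\sum_jx_j,\qquad \eps_j=x_j/X,\qquad \eps=\xmax/X,\qquad
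 V_j=\sum_{k\ne j}\Lambda_{jk},\qquad \kappa=(1+C^2)^{-2}.
\]
Since $\kappa x_jx_k\le\Lambda_{jk}\le p_{jk}\le x_jx_k$, we have
\begin{equation}\label{sizes}
 \kappa x_j(X-C)\le V_j\le d_j\le x_j(X+1),\qquad
 V_j\le\sigma_j^2\le V_j+2x_j .
\end{equation}
Hence $S\asymp X^2$ and $\eps\asymp\dmax/S$. Also $x_j\ge1/(X+1)$, because
$d_j\ge1$. Note that $\sum_j\eps_j=1$.

Let $w_j(z)=h(z)\prod_{k\ne j}(1+x_kz)$ and $z_j=x_je^{i\theta_j}$. Define
complex measures of total mass~1 on $[-\pi,\pi]$ by
\[
 d\mu_j=\frac{w_j(z_j)\,e^{-id_j\theta_j}}{2\pi\,w_j(x_j)\Prob(Y_j=d_j)}
 \,d\theta_j .
\]
Cauchy's formula for the coefficient of $\zvec^{\dvec}$ in $F$ becomes
\begin{equation}\label{cauchy}
 \frac{G_D(\dvec)}{\widehat G}=\int\prod_{j<k}(1+f_{jk})\prod_jd\mu_j,\qquad
 1+f_{jk}=\frac{(1+z_jz_k)(1+x_jx_k)}{(1+z_jx_k)(1+x_jz_k)},
\end{equation}
where the denominators cancel against factors of the $w_j$. We will often use
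\begin{equation}\label{bern}
 \abs{1+p(e^{i\theta}-1)}\le\exp\bigl(-p(1-p)(1-\cos\theta)\bigr)
 \qquad(0\le p\le1).
\end{equation}
It bounds the characteristic function of $Y_j-d_j$ by $e^{-V_j(1-\cos\theta)}$.
Near $\theta=0$, the logarithm of that function is $-\frac12\sigma_j^2\theta^2$
plus an imaginary multiple of $\theta^3$ of size $O_C(d_j\abs\theta^3)$ plus
$O_C(d_j\theta^4)$. Fourier inversion therefore gives
\begin{equation}\label{llt}
 \Prob(Y_j=d_j)=(2\pi\sigma_j^2)^{-1/2}\bigl(1+O_C(1/d_j)\bigr).
\end{equation}
If $d_j$ is bounded, then $x_j=O(1/X)$ and $Y_j$ is asymptotically Poisson with
mean $d_j$. So in all cases $\Prob(Y_j=d_j)\ge d_j^{-1/2}/K$, and
\begin{equation}\label{mubound}
 \abs{d\mu_j}\le K\sqrt{d_j}\,e^{-d_j\theta_j^2/K}\,d\theta_j .
\end{equation}

We call the vertices in $L=\{j:x_j>\eta\}$ \emph{large}, and those in
$M=\{j:x_j\le\eta\}$ \emph{small}. Let $X_L$ and $X_M$ be the corresponding
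parts of $X$. Then $\abs L\le X/\eta$, and $d_k\asymp X$ for $k\in L$. Let
$\Gamma_j=\{\theta_j:\abs{z_j-x_j}\le2\eta\}$. For a small vertex this is the
whole circle. For a large vertex, its complement has $\abs{\mu_j}$-measure
$O(e^{-\Omega(X)})$.

Let $\zeta(z)=(z-r)/(1+rz)$ with $r=C/(1+C)$. Then $\abs\zeta\le r<1$ on
$[0,C]$. So there are $\rho\in[\frac12,1)$ and $\rho_0\in(0,\frac1{4C}]$,
depending only on $C$, such that $\abs\zeta\le\rho$ on each disc
$U_j=\{z:\abs{z-x_j}\le\rho_0\}$. If all $x_j$ equal some $x\le1$, the same
holds with $r=x$, and we make that choice in Section~\ref{s:regular}. We assume
$4\eta\le\rho_0$. Put $c_m=(-1)^{m+1}/m$. The identity
\begin{equation}\label{mobius}
 1+\zeta(z)\zeta(z')=\frac{(1+r^2)(1+zz')}{(1+rz)(1+rz')}
\end{equation}
shows that, for $z_j\in U_j$ and $z_k\in U_k$, including the case $j=k$,
\begin{equation}\label{Ejk}
 E_{jk}:=\log(1+f_{jk})=\sum_{m\ge1}c_m
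 \bigl(\zeta(z_j)^m-\zeta(x_j)^m\bigr)\bigl(\zeta(z_k)^m-\zeta(x_k)^m\bigr).
\end{equation}
If $j$ is small, then for all angles we also have
\begin{equation}\label{Esmall}
 E_{jk}=\sum_{m\ge1}c_m(z_j^m-x_j^m)(z_k^m-x_k^m).
\end{equation}

For complex $s$ with $\abs s\le2$, and for $\psi$ analytic on $U_j$, define
\[
 A_j(\psi)=\int_{\Gamma_j}
 \exp\bigl(\psi(z_j)-\psi(x_j)-\tfrac s2E_{jj}\bigr)\,d\mu_j .
\]
Let $g_1,g_2,\ldots$ be independent standard normal variables, and put
\[
 \norm g=\sum_m\rho^m\abs{g_m},\qquad
 \phi(z)=\sum_m\sqrt{c_m}\,g_m\zeta(z)^m .
\]
By Cauchy--Schwarz, $\E\exp(\norm g^2/K)\le2$ for large enough $K$. Since
$\E e^{ag_m}=e^{a^2/2}$ for complex $a$, equation~\eqref{Ejk} gives
\begin{equation}\label{Zs}
 Z(s):=\int_{\prod\Gamma_j}\exp\Bigl(s\sum_{j<k}E_{jk}\Bigr)\prod_jd\mu_j
 =\E\prod_{j=1}^nA_j(\sqrt s\,\phi).
\end{equation}
Let $\cD$ be the set of complex numbers at distance less than $\tau^2$ from
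$[0,1]$. The aim of this section is the following result.

\begin{thm}\label{interp}
There are an entire function $Z^*$ and a constant $s_0>0$ such that
\begin{enumerate}
\item[(i)] $Z^*(s)=O(1)$ for $s\in\cD$;
\item[(ii)] $G_D(\dvec)/\widehat G=\gamma_DZ^*(1)+O(e^{-\Omega(X)})$;
\item[(iii)] $Z^*(s)=Z(s)+O(e^{-\Omega(X)})$ for $\abs s\le s_0$.
\end{enumerate}
\end{thm}

\subsection{Some technical lemmas}\label{ss:lemmas}

Write $m_{j,a}=\int_{\Gamma_j}(z_j-x_j)^a\,d\mu_j$. Let $B_{j,a}$ be the
coefficient of $(z_j-x_j)^a$ in the Taylor series of the integrand of
$A_j(\psi)$.

\begin{lemma}\label{moments}
We have $\bar p_j=O(x_j\xmax)$, $m_{j,0}=1+O(e^{-\Omega(X)})$, and
\[
 m_{j,1}=-\frac{x_j\bar p_j}{\sigma_j^2}+O(\eps_j\eps),\qquad
 m_{j,2}=-\frac{x_j^2}{\sigma_j^2}+O(\eps_j\eps),\qquad
 m_{j,3}=O(\eps_j/X).
\]
Also $m_{j,a}=O(\eps_j^2)$ for fixed $a\ge4$. If
$u=\eps_j^{1/2}(1+\sup_{U_j}\abs\psi)$, then for each fixed $R$,
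\begin{equation}\label{Aexp}
 A_j(\psi)=\sum_{a=0}^Rm_{j,a}B_{j,a}+O\bigl(u^{R+1}e^{O(u^2)}\bigr),
 \qquad\text{and}\qquad \abs{A_j(\psi)}\le e^{O(u^2)} .
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $j$ from $x,z,w,\sigma,\bar p,m$ and put $t=z-x$. By
\eqref{mubound}, $\int\abs t^a\abs{d\mu_j}=O(\eps_j^{a/2})$. This settles the
case $a\ge4$.

Let $T(z)=zw'(z)/w(z)$. Then $T(x)=d_j$, $xT'(x)=\sigma^2$ and
$x^2T''(x)=-2\bar p\sigma^2$. Each derivative of $T$ of fixed order at least~2
is $O(X\xmax)$ on $U_j$. Hence $\bar p/x=O(\xmax)$ and
\[
 T(z)-d_j=\frac{\sigma^2}x\Bigl(t-\frac{\bar p}x\,t^2+\beta t^3
 +O(\xmax\abs t^4)\Bigr),\qquad\beta=O(\xmax).
\]
Integrate the $\theta$-derivative of $t^aw(z)z^{-d_j}$ over $\Gamma_j$. The
boundary terms are absent or exponentially small, so
\[
 m_{a+1}-\frac{\bar p}x\,m_{a+2}+\beta m_{a+3}+O(\xmax\eps_j^{2+a/2})
 =-\frac{ax}{\sigma^2}(xm_{a-1}+m_a).
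\]
Here $x/\sigma^2\asymp1/X$. Taking $a=0$ gives $m_1=O(\xmax\eps_j)$. Then
$a=2$ gives the estimate of $m_3$, and $a=1$ gives that of $m_2$. Taking $a=0$
once more gives that of $m_1$.

Let $H=1+\sup_{U_j}\abs\psi$. By Cauchy's estimates, the Taylor series of the
exponent in $A_j(\psi)$ is majorised by $KHt/(1-t/\rho_0)$. So the Taylor
remainder of the integrand is $O\bigl((H\abs t)^{R+1}e^{KH\abs t}\bigr)$.
Integrating this against~\eqref{mubound} gives the expansion in~\eqref{Aexp}.
The case $R=1$, together with $m_1=O(\eps_j)$, gives the upper bound.
\end{proof}

The next lemma retains the cancellation at small vertices.

\begin{lemma}\label{coeff}
\textup{(a)} Let $\Theta(z)=\sum_{m\ge1}\Theta_mz^m$ with $\Theta_1\ne0$, let
$\ell\ge1$, and suppose that
\[
 \beta:=\sum_{m\ge2}m\,\abs{\Theta_m/\Theta_1}\,
 \bigl(2\ell/\abs{\Theta_1}\bigr)^{m-1}\le\tfrac12 .
\]
Then $[z^\ell]\,e^{\Theta}=(\Theta_1^\ell/\ell!)\prod_{k=1}^\ell(1+\beta_k)$,
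where $\abs{\beta_k}\le\beta$ and $\beta_k$ depends analytically on the
coefficients of $\Theta$.

\textup{(b)} Let $R(\zvec)=\sum_{\avec}R_{\avec}\zvec^{\avec}$ be a power
series, and let $T\ge\abs y$ with $T>0$. Then
\[
 \bigl\lvert[\zvec^{\dvec}]\,e^{y\sum z_j}R(\zvec)\bigr\rvert\le
 \prod_j\frac{T^{d_j}}{d_j!}\;\sum_{\avec}\abs{R_{\avec}}\prod_j(d_j/T)^{a_j}.
\]
\end{lemma}

\begin{proof}
The coefficients $e_k$ of $e^\Theta$ satisfy
$ke_k=\sum_{m=1}^km\Theta_me_{k-m}$. Write $ke_k=\Theta_1e_{k-1}(1+\beta_k)$.
If the bound holds for the earlier indices, then
$\abs{e_{k-m}/e_{k-1}}\le(2\ell/\abs{\Theta_1})^{m-1}$, and so
$\abs{\beta_k}\le\beta$. This proves~(a) by induction. For~(b), expand the
product and use $1/(d_j-a_j)!\le d_j^{a_j}/d_j!$.
\end{proof}

The linear coefficient of $\log w_j$ is $X+O_C(1)$, and its $m$th coefficient
is $O_C(C^mX)$. Using part~(a) for the last estimate, we obtain for $j\in M$
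that
\begin{equation}\label{smallfacts}
\begin{gathered}
 d_j=x_jX(1+O_C(\eta)),\qquad \log w_j(x_j)=x_jX(1+O_C(\eta)),\\
 [z^{d_j}]\,w_j=\frac{X^{d_j}}{d_j!}\exp\bigl(O_C(\eta x_jX)\bigr).
\end{gathered}
\end{equation}
For $\psi(z)=\sum_{m\ge1}y_mz^m$, put $\norm\psi=\sum_m\abs{y_m}(2C)^{-m}$.
This bounds $\abs\psi$ on $U_j$ for every $j\in M$.

\begin{lemma}\label{small}
If $j\in M$, $\abs s\le2$ and $\abs{y_1}\le X/2$, then
\[
 \log\abs{A_j(\psi)}\le\eps_j\Bigl(-\tfrac12\Re(y_1^2)
 +K\bigl(\eta+\abs{y_1}/X\bigr)\norm\psi^2+O(1+\norm\psi)\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\Theta=\log w_j+\psi-\frac s2(E_{jj}-E_{jj}(0))$, where $E_{jj}$ is viewed
as a function of $z_j$. Then
\[
 A_j(\psi)=e^{-\psi(x_j)-sE_{jj}(0)/2}\;
 \frac{[z^{d_j}]\,e^\Theta}{[z^{d_j}]\,w_j}.
\]
We have $\Theta_1=X+y_1+O_C(1)$ and
$\abs{\Theta_m}\le K(2C)^m(X+\norm\psi)$. In particular
$d_j/\abs{\Theta_1}\le3x_j$. Supposing, as we may, that $A_j(\psi)\ne0$, define
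$J(\psi)$ by
\[
 A_j(\psi)=\exp\Bigl(x_jX\bigl(\log(1+y_1/X)-y_1/X\bigr)+J(\psi)\Bigr).
\]
The first term in the exponent is
$\eps_j\bigl(-\frac12y_1^2+O_C(\abs{y_1}^3/X)\bigr)$, so it remains to bound
$\Re J$.

Lemma~\ref{coeff}(b) and~\eqref{smallfacts} give
$\Re J\le K\eta x_j(X+\norm\psi)$. If $\norm\psi>X/(4C)$, this is at most
$K\eta\eps_j\norm\psi^2$.

On the ball $\norm\psi\le X/(4C)$, Lemma~\ref{coeff}(a) applies with
$\beta\le K\eta$. So $J$ can be taken analytic on this ball, with
$\abs J\le K\eta x_jX$. Cauchy's estimates on complex lines through $0$ show
that $J$ differs from its Taylor polynomial of degree~1 by at most
$K\eta x_jX(\norm\psi/X)^2=K\eta\eps_j\norm\psi^2$. By Lemma~\ref{moments},
$A_j(0)=1+O(\eps_j)$, and the linear part of $A_j$ at $0$ is
$m_{j,1}\psi'(x_j)+O(\eps_j\norm\psi)=O(\eps_j\norm\psi)$. Hence that Taylor
polynomial has real part $O(\eps_j(1+\norm\psi))$.
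\end{proof}

We turn to the large vertices. Let $\nu$ be the probability measure under which
the angles $\theta_k$, $k\in L$, are independent with densities proportional to
$e^{-V_k(1-\cos\theta_k)}$. By~\eqref{llt} and $\abs L=O(X)$,
\begin{equation}\label{vonmises}
 \prod_{k\in L}\frac{e^{-V_k(1-\cos\theta_k)}\,d\theta_k}{2\pi\Prob(Y_k=d_k)}
 =\bigl(1+O(1/X)\bigr)^{\abs L}\,d\nu=O(1)\,d\nu .
\end{equation}
In particular, $\mu_L=\prod_{k\in L}\mu_k$ satisfies $\abs{\mu_L}\le O(1)\nu$.
With all sums over $j,k$ running through $L$, define
\begin{gather*}
 \xi_k=\sin\theta_k,\qquad \alpha=\sum_kx_k(1-\cos\theta_k),\\
 \ell_m=\sum_kx_k(x_k/C)^{m-1}\xi_k,\qquad
 \ell'_m=\sum_kx_k(\zeta(x_k)/\rho)^{m-1}\zeta'(x_k)\,\xi_k,\\
 \cN^2=\sum_{m\ge1}\rho^m(\ell_m^2+\ell_m'^{\,2}),\qquad
 \cQ_s=-s\sum_{j,k}\Lambda_{jk}\xi_j\xi_k+s^2\frac{X_M}X\,\ell_1^2
 \quad(0\le s\le1).
\end{gather*}
Differentiating the logarithm of~\eqref{mobius} in both variables gives
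\begin{equation}\label{Lambdaform}
 \sum_{j,k}\Lambda_{jk}\xi_j\xi_k=\sum_mc_mm^2\rho^{2m-2}\ell_m'^{\,2}
 =O_C(\cN^2).
\end{equation}

\begin{lemma}\label{integrable}
Let $K_1$ depend only on $C$, and for $0\le s\le1$ put
\[
 \Xi_s=\mathbf 1_{\{\alpha\le\tau^2X\}}
 \exp\bigl(\tfrac12\cQ_s+K_1\tau(\cN^2+\norm g^2)+K_1\alpha^2/\tau\bigr).
\]
If $\tau$ is small enough, then $\E\int\Xi_s^\beta\,d\nu=O(1)$ for some
constant $\beta>1$. Moreover,
$\E\int\exp\bigl(s_1(\cN^2+\norm g^2+\alpha^2)\bigr)\,d\nu=O(1)$ for some
constant $s_1>0$, and
\begin{equation}\label{alphatail}
 \nu(\alpha\ge t)\le\exp\bigl(O(X)-\kappa Xt/4\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $T=\sum_kx_k\xi_k^2$, so that $\ell_1^2\le X_LT$. Since
$\xi_j^2+\xi_k^2+2s\xi_j\xi_k\ge0$, symmetrising gives
\begin{equation}\label{gap}
 \sum_{j,k}\Lambda_{jk}(\xi_k^2+s\xi_j\xi_k)\ge
 \kappa\sum_{j,k}x_jx_k(\xi_k^2+s\xi_j\xi_k)\ge\kappa X_LT .
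\end{equation}
The small vertices contribute at least $(1-2C\eta)x_kX_M$ to $V_k$, and
$\Lambda_{kk}\le Cx_k$. Therefore
\[
 \sum_kV_k\xi_k^2-\cQ_s\ge\bigl(\kappa X_L+X_M^2/X-2C\eta X-C\bigr)T
 \ge\frac\kappa2XT\ge\frac\kappa2\sum_kV_k\xi_k^2,
\]
where we used $\kappa X_L+X_M^2/X\ge\frac34\kappa X$.

In terms of the Bessel function $I_0$, which satisfies $I_0'\le I_0$, we have
\[
 \int e^{t\xi_k}\,d\nu=I_0\Bigl(\sqrt{V_k^2+t^2}\Bigr)\big/I_0(V_k)
 \le e^{t^2/(2V_k)}
\]
for real $t$. Put $\tilde\xi_k=\sqrt{V_k}\,\xi_k$. Let $B$ be a real symmetric
matrix whose eigenvalues are less than~1, and let $B_+$ be its positive part.
We use a standard linearisation (see~\cite{HKZ}). Write
$\exp(\frac12\tilde\xi^{\mathsf T}B_+\tilde\xi)$ as the mean of
$\exp(y^{\mathsf T}\tilde\xi)$, where $y$ is centred normal with covariance
$B_+$, and integrate over $\nu$ first. This gives
\begin{equation}\label{subgauss}
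 \int\exp(\tfrac12\tilde\xi^{\mathsf T}B\tilde\xi)\,d\nu\le\det(I-B_+)^{-1/2}.
\end{equation}
In the variables $\tilde\xi_k$, the positive semidefinite form $\cN^2$ has
trace at most $K\sum_kx_k^2/V_k\le K$. So, for small $\tau$, the form
$\cQ_s+2K_1\tau\cN^2$ has eigenvalues at most $1-\kappa/3$. It is also at most
$K\cN^2$, so its positive part has trace at most $K$. Choose $\beta>1$ with
$\beta^2(1-\kappa/3)\le1-\kappa/4$. Then~\eqref{subgauss} shows that
$\exp(\frac12\cQ_s+K_1\tau\cN^2)$ is bounded in $L^{\beta^2}(\nu)$.

Next, $\int e^{V_k(1-\cos\theta_k)/2}\,d\nu\le K$ for each $k\in L$, and
$\sum_kV_k(1-\cos\theta_k)\ge\kappa X\alpha/2$. Markov's inequality
gives~\eqref{alphatail}. When $\alpha\le\tau^2X$ we have
$\alpha^2/\tau\le\tau X\alpha$. Splitting at a large constant value of $\alpha$
and using~\eqref{alphatail}, we see that
$\mathbf 1_{\{\alpha\le\tau^2X\}}e^{K\alpha^2/\tau}$ has integral $O(1)$ if
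$K\tau<\kappa/16$. The factor involving $g$ is independent of the angles, so
H\"older's inequality proves the first claim. The second follows in the same
way, using $\alpha\le2X$.
\end{proof}

\subsection{Proof of the interpolation theorem (Theorem~\ref{interp})}

\emph{Step 1: localisation.}
Let $P_L=\sum_{k\in L}z_k$ and $P_M=\sum_{j\in M}z_j$. Let $F_L$ be the product
of those factors of $F$ that involve only large vertices. Then
$F=F_L\exp(P_LP_M+\frac12P_M^2)\,R$, where
\[
 \log R=\sum_{m\ge2}c_m\Bigl(\sum_{j\in M}z_j^m\Bigr)
 \Bigl(\sum_{k\in L}z_k^m+\frac12\sum_{j\in M}z_j^m\Bigr)
 +\sum_{j\in M}\log\frac{h(z_j)}{(1+z_j^2)^{1/2}} .
\]
When $\abs{z_j}\le3x_j$ for $j\in M$, the absolute values of the terms of this
power series sum to at most $K\eta X^2$. Inserting
$1=(2\pi)^{-1/2}\int_{\mathbb R}e^{-(t-P_M)^2/2}\,dt$ into the Cauchy integral
gives
\begin{equation}\label{outer}
 G_D(\dvec)=\iint\frac{e^{-t^2/2}F_L(\zvec_L)}{(2\pi)^{\abs L+1/2}\zvec_L^{\dvec_L}}
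 \;\bigl[\zvec_M^{\dvec_M}\bigr]\bigl(e^{(t+P_L)P_M}R\bigr)\,dt\,d\theta_L .
\end{equation}
Apply Lemma~\ref{coeff}(b) with $T=\max\{\abs{t+P_L},X/2\}$. It bounds the
coefficient in~\eqref{outer} by $e^{K\eta X^2}\prod_{j\in M}T^{d_j}/d_j!$.
By~\eqref{bern},
\[
 \abs{F_L(\zvec_L)}\le F_L(\xvec_L)
 \exp\bigl(-\tfrac\kappa2\bigl(X_L^2-(\Re P_L)^2\bigr)+KX\bigr).
\]
On the other hand, \eqref{llt} and~\eqref{smallfacts} give
\[
 \widehat G=F_L(\xvec_L)\,\xvec_L^{-\dvec_L}
 \exp\bigl(-\tfrac12X_M^2+O_C(\eta X^2)\bigr)\prod_{j\in M}\frac{X^{d_j}}{d_j!}.
\]
Put $u=t/X$, $m=X_M/X$ and $a=P_L/X$, so that $\abs a\le1-m$. The integrand
of~\eqref{outer} then has modulus at most
$\widehat G\exp\bigl(X^2\Psi+K\eta X^2(1+u^2)\bigr)$, where
\[
 \Psi=\tfrac12(m^2-u^2)+m\log\max\{\abs{u+a},\tfrac12\}
 -\tfrac\kappa2\bigl((1-m)^2-(\Re a)^2\bigr).
\]
We claim that $\Psi\le0$, with equality only when $(u,a)=\pm(m,1-m)$. If
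$\abs{u+a}\ge\frac12$, this follows from
$\log\abs{u+a}\le\abs{u+a}-1\le\abs u-m$. Otherwise
$\frac12m^2-m\log2<0$ for $m>0$, while for $m=0$ equality would force $u=0$ and
$a=\pm1$. This proves the claim.

Let $\cR$ be the region
\[
 \abs{t-X_M}\le\tau X,\qquad\alpha\le\tau^2X,
\]
and let $\cR'$ be its image under $(t,\zvec_L)\mapsto(-t,-\zvec_L)$. These
regions are disjoint. We have $\Psi\le-u^2/4$ for large $\abs u$. So, by
compactness, $\Psi\le-\tau'(1+u^2)$ outside $\cR\cup\cR'$, where $\tau'>0$
depends only on $C$ and $\tau$. Choose $\eta$ so that $K\eta<\tau'/2$. Then the
complement of $\cR\cup\cR'$ contributes $O(e^{-\Omega(X^2)})$ to
$G_D(\dvec)/\widehat G$.

If $D\ne1$, then $F(-\zvec)=F(\zvec)$ and $S$ is even, so $\cR$ and $\cR'$
contribute equally. If $D=1$, the contribution of $\cR'$ is, up to sign, the
contribution of $\cR$ after each factor $1+z_j$ of $F$ is replaced by $1-z_j$.

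\medskip\noindent\emph{Step 2: the function $Z^*$.}
Let $\Delta_m=\sum_{k\in L}(z_k^m-x_k^m)$ and
\[
 \psi_s(z)=\sum_{m\ge1}y_mz^m,\qquad
 y_m=\sqrt s\,\sqrt{c_m}\,g_m+sc_m\Delta_m .
\]
By~\eqref{Esmall}, for fixed $\zvec_L$,
\begin{equation}\label{HSsmall}
 \E\prod_{j\in M}A_j(\psi_s)=\int\exp\Bigl(s\sum_{j<k,\ \{j,k\}\not\subseteq L}
 E_{jk}\Bigr)\prod_{j\in M}d\mu_j .
\end{equation}
When $s=1$, the integral over $g_1$ here is the integral over $t$ in Step~1,
with $g_1=t-X_M$. We make this identification in the definition of $\cR$. Then
the contribution of $\cR$ to $G_D(\dvec)/\widehat G$ is
\begin{equation}\label{Rpart}
 \E\int\mathbf 1_{\cR}\prod_{\substack{j<k\\ j,k\in L}}(1+f_{jk})
 \prod_{j\in M}A_j(\psi_1)\,d\mu_L .
\end{equation}
With $\Gamma_L=\prod_{k\in L}\Gamma_k$, define
\begin{equation}\label{Zstar}
 Z^*(s)=\E\int_{\Gamma_L}\mathbf 1_{\cR}
 \exp\Bigl(s\sum_{\substack{j<k\\ j,k\in L}}E_{jk}\Bigr)
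 \prod_{j\in M}A_j(\psi_s)\,d\mu_L .
\end{equation}
This is entire in $\sqrt s$. It is even in $\sqrt s$, by the symmetry
$g\mapsto-g$, and so it is entire in $s$.

\medskip\noindent\emph{Step 3: proof of \textup{(i)}.}
Let $s\in\cD$ and let $s'$ be the nearest point of $[0,1]$. Since
$e^{im\theta}-1=im\sin\theta+O_C(m^2(1-\cos\theta))$, we have
\begin{equation}\label{psinorm}
 \norm{\psi_s}\le K\abs s^{1/2}(\norm g+\cN+\alpha).
\end{equation}
On $\cR$ we have $\abs{\Delta_1}\le\sqrt{2X\alpha}$, and hence
$\abs{y_1}\le K\tau X$. Also $\Delta_1=-\alpha+i\ell_1$ and
$\abs{\Im\sqrt s}\le\tau$, so
$\Im y_1=s'\ell_1+O_C(\tau(\norm g+\cN+\alpha))$. We now sum Lemma~\ref{small}
over $j\in M$, using $-\Re(y_1^2)\le(\Im y_1)^2$. On $\cR$ this gives
\begin{equation}\label{Mbound}
 \prod_{j\in M}\abs{A_j(\psi_s)}\le O(1)\exp\Bigl(\frac{X_M}{2X}s'^2\ell_1^2
 +K\tau(\norm g^2+\cN^2+\alpha^2)\Bigr).
\end{equation}
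On $\Gamma_L$, Taylor's theorem and Cauchy's estimates give
\[
 \sum_{k\in L}\bigl(\zeta(z_k)^m-\zeta(x_k)^m\bigr)
 =im\rho^{m-1}\ell'_m+O_C(\rho^m\alpha),\qquad
 \sum_{k\in L}\abs{E_{kk}}\le K\alpha .
\]
Hence, by~\eqref{Ejk} and~\eqref{Lambdaform},
\begin{equation}\label{Lbound}
 \sum_{\substack{j<k\\ j,k\in L}}E_{jk}
 =-\frac12\sum_{j,k\in L}\Lambda_{jk}\xi_j\xi_k+O_C(\alpha\cN+\alpha^2+\alpha).
\end{equation}
Since $2\alpha\cN\le\tau\cN^2+\alpha^2/\tau$, the integrand of~\eqref{Zstar} is
$O(\Xi_{s'})$ for a suitable $K_1$ depending only on $C$. Now (i) follows from
Lemma~\ref{integrable} and $\abs{\mu_L}\le O(1)\nu$.

\medskip\noindent\emph{Step 4: proof of \textup{(ii)}.}
We need a substitute for~\eqref{Lbound} that holds for all angles. Put
$b_k=1-\cos\theta_k$, so that
$1-\cos(\theta_j+\theta_k)=b_j+b_k-b_jb_k+\xi_j\xi_k$. Cancel the denominators
of the factors $1+f_{jk}$ against $\mu_L$. Apply~\eqref{bern} to each remaining
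factor $1+z_jz_k$ with $j,k\in L$, and to each factor $1+x_jz_k$ with $j\in M$
and $k\in L$. Using also $\abs{h(z_k)}\le h(x_k)$ and~\eqref{vonmises}, we find
that
\begin{align*}
 \Bigl\lvert\prod_{\substack{j<k\\ j,k\in L}}(1+f_{jk})\,d\mu_L\Bigr\rvert
 &\le O(1)\exp\Bigl(\sum_{\substack{j<k\\ j,k\in L}}
   \Lambda_{jk}(b_jb_k-\xi_j\xi_k)\Bigr)\,d\nu\\
 &\le O(1)\exp\Bigl(-\frac12\sum_{j,k\in L}\Lambda_{jk}\xi_j\xi_k
   +\frac{\alpha^2}2+C\alpha\Bigr)\,d\nu .
\end{align*}
The bound~\eqref{Mbound} did not require $\theta_L\in\Gamma_L$. So the
integrand of~\eqref{Rpart}, taken with respect to $\nu$, is $O(\Xi_1)$. The
complement of $\Gamma_L$ has $\nu$-measure $O(e^{-\Omega(X)})$. By H\"older's
inequality and Lemma~\ref{integrable}, the expression~\eqref{Rpart} equals
$Z^*(1)+O(e^{-\Omega(X)})$. This proves~(ii) for $D\ne1$.

For $D=1$ we must also bound the contribution of $\cR'$. At the small vertices,
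replacing $1+z_j$ by $1-z_j$ adds $\log\frac{1-z}{1+z}$ to $\psi_1$. This
function has bounded norm and real coefficients, so~\eqref{Mbound} still holds.
The replacement also introduces the factor
$\prod_{j\in M}\frac{1-x_j}{1+x_j}\le e^{-2X_M}$. At the large vertices,
\eqref{bern} gives
\[
 \prod_{k\in L}\frac{\abs{1-z_k}}{1+x_k}\le
 \exp\Bigl(-\kappa\sum_{k\in L}x_k(1+\cos\theta_k)\Bigr)
 =e^{-2\kappa X_L+\kappa\alpha}.
\]
Since $\alpha\le\tau^2X$, the integrand is now $O(e^{-\kappa X}\Xi_1)$. This
completes~(ii).

\medskip\noindent\emph{Step 5: proof of \textup{(iii)}.}
If $\mathbf 1_{\cR}$ is removed from~\eqref{Zstar}, then the result is $Z(s)$,
by~\eqref{HSsmall}. By \eqref{Aexp}, \eqref{psinorm} and~\eqref{Lbound}, the
integrand is then at most
\[
 \exp\bigl(O(1)+O(\abs s)(\norm g^2+\cN^2+\alpha^2)\bigr).
\]
For small enough $\abs s$, Lemma~\ref{integrable} shows that this has bounded
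second moment. The complement of $\cR$ has probability $O(e^{-\Omega(X^2)})$,
by~\eqref{alphatail} and the normal tail bound. Now (iii) follows from
Cauchy--Schwarz.\qed

\medskip
We will use the theorem in the following form.

\begin{cor}\label{transfer}
There is a constant $\omega>0$ for which the following holds for every fixed
$A>0$. Let $\cG$ and $\cP$ be functions of $\sqrt s$ and $g$ such that
$\abs\cG\le K(1+\abs s\,\norm g^2)$ and $\cP=O\bigl((1+\norm g)^{O(1)}\bigr)$
for $\abs s\le1$. Suppose that
\[
 \prod_jA_j(\sqrt s\,\phi)=e^{\cG}\bigl(\cP+O(X^{-A})\bigr)
 \qquad\text{when $\abs s\le1$ and $\norm g\le\log X$}.
\]
Suppose also that $\E(e^{\cG}\cP)$, defined for small $s$, continues to an
analytic function $\widetilde Z=O(1)$ on $\cD$. Then
$G_D(\dvec)/\widehat G=\gamma_D\widetilde Z(1)+O(X^{-\omega A})$.
\end{cor}

\begin{proof}
By~\eqref{Aexp},
$\prod_j\abs{A_j(\sqrt s\,\phi)}\le\exp(O(1+\abs s\,\norm g^2))$. Decrease
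$s_0$, independently of $A$, so that $s_0<\tau^2$ and so that this product,
$e^{\cG}$ and $e^{\cG}\cP$ have bounded second moments for $\abs s\le s_0$. We
have $\Prob(\norm g>\log X)=O(e^{-\Omega(\log^2X)})$. So~\eqref{Zs} and
Theorem~\ref{interp}(iii) give $Z^*-\widetilde Z=O(X^{-A})$ for
$\abs s\le s_0$.

The two-constants theorem~\cite[Section~4.3]{Ran} provides $\omega\in(0,1)$,
depending only on $\tau$ and $s_0$, such that
\[
 \abs{f(1)}\le\Bigl(\,\sup_{\abs s\le s_0}\abs f\Bigr)^{\omega}
 \Bigl(\sup_{\cD}\abs f\Bigr)^{1-\omega}
\]
for every bounded analytic function $f$ on $\cD$. Apply this to
$f=Z^*-\widetilde Z$, and use parts (i) and~(ii) of Theorem~\ref{interp}.
\end{proof}

\section{The general case}\label{s:general}

\subsection{Existence of a bounded fitting vector}

We first prove the last sentence of Theorem~\ref{general}. Choose $C\ge1$ with
$p:=C^2/(1+C^2)>1-\delta$. The function $\log F(\xvec)-\sum_jd_j\log x_j$
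attains its minimum on $(0,C]^n$, since it tends to infinity when any $x_j$
tends to $0$. At a minimiser we have $\E Y_j\le d_j$, with equality when
$x_j<C$. It is enough to show that $J=\{j:x_j=C\}$ is empty.

Suppose that $1\in J$, and put $T=\sum_{k\notin J}p_{1k}$. Then
$p\abs J+T\le\E Y_1+1\le\dmax+1$. We have $p\,p_{kl}\le p_{1k}p_{1l}$ for all
$k,l$, because this inequality rearranges to $(C-x_k)(C-x_l)\ge0$. Also, a loop
at $k$ has probability at most $p_{1k}$. Hence
\[
 S\le\abs J\dmax+\sum_{k\notin J}\E Y_k
 \le\abs J\dmax+\abs JT+\frac{T^2}p+2T
 \le\frac{(\dmax+1)^2}p+2(\dmax+1).
\]
For large $S$, this contradicts $\dmax^2\le(1-\delta)S$.

\subsection{Proof of the general theorem (Theorem~\ref{general})}

We have $W_{jk}=O(\sqrt{\eps_j\eps_k}\,)$, so $\tr W$ and $\tr W^2$ are $O(1)$.
The inequality~\eqref{gap}, with $s=1$ and with $L$ replaced by the set of all
vertices, holds for every real vector $\xi$. Together with~\eqref{sizes}, it
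shows that all eigenvalues of $W$ are at least $-1+\kappa/2$. Hence
$\log\det(I+sW)$ and $(I+sW)^{-1}$ are analytic and bounded on $\cD$.

Put $\psi=\sqrt s\,\phi$, and consider polynomials in $s$ and the derivatives
$\psi^{(a)}(x_j)$, $a\ge1$. We say that such a polynomial has \emph{weight $t$}
if its degree and the orders $a$ are bounded, and the absolute values of its
coefficients sum to $O(t)$. Each $B_{j,a}$ has weight~1. Omitting the argument
$x_j$, we have
\begin{gather*}
 B_{j,1}=\psi',\qquad
 B_{j,2}=\frac{\psi''+\psi'^2}2-\frac s{2(1+x_j^2)^2},\\
 B_{j,3}=\frac{\psi'''+3\psi'\psi''+\psi'^3}6-\frac{s\psi'}{2(1+x_j^2)^2}
 +\frac{sx_j}{(1+x_j^2)^3}.
\end{gather*}
Define
\begin{gather*}
 \chi_j=\frac{x_j\phi'(x_j)}{\sigma_j},\qquad
 \cL=-\sum_j\frac{\bar p_jx_j\phi'(x_j)+\frac12x_j^2\phi''(x_j)}{\sigma_j^2},\\
 \cG=\sqrt s\,\cL-\frac s2\chi^{\mathsf T}\chi+\frac s2\tr W .
\end{gather*}
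Fix $A$ with $\omega A\ge2$, and let $\abs s\le1$ and $\norm g\le\log X$.
Apply~\eqref{Aexp} with $R$ large, and expand the logarithm to high order.
Since $m_{j,a}=O(\eps_j)$ for $a\ge1$, the nonlinear terms of the logarithms
have total weight $\sum_j\eps_j^2\le\eps$. So Lemma~\ref{moments} gives
\[
 \sum_j\log A_j(\psi)=\cG+\sum_jm_{j,3}B_{j,3}+\cP_1+O(X^{-A}),
\]
where $\cP_1$ has weight $\eps$. The sum involving $m_{j,3}$ has weight $1/X$,
and $X^{-2}=O(\eps)$. Expanding the exponential, we obtain
\begin{equation}\label{prodA}
 \prod_jA_j(\psi)=e^{\cG}\Bigl(1+\sum_jm_{j,3}B_{j,3}+\cP_2+O(X^{-A})\Bigr),
\end{equation}
where $\cP_2$ has weight $\eps$.

We now evaluate the Gaussian integrals. By~\eqref{mobius}, for $a,b\ge1$,
\begin{equation}\label{cov}
 \E\bigl(\phi^{(a)}(x_j)\,\phi^{(b)}(x_k)\bigr)
 =\frac{\partial^{a+b}}{\partial z^a\,\partial z'^{\,b}}\log(1+zz')
 \Big|_{z=x_j,\,z'=x_k}.
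\end{equation}
For bounded $a,b$ this is $O(1)$. If $a\ne b$ it is $O(\xmax)$, since the
derivative vanishes at the origin. It also follows that
$\E(\chi\chi^{\mathsf T})=W$.

Let $\cM$ be a linear combination of the values $\phi^{(a)}(x_j)$, and put
$b_{\cM}=\E(\cM\chi)$. We can write $e^{-s\chi^{\mathsf T}\chi/2}$ as the mean
of $e^{i\sqrt s\,y^{\mathsf T}\chi}$ over a standard normal vector $y$.
Averaging over $g$ first, we get for small $s$ that
\begin{equation}\label{gauss}
 \E\,e^{\sqrt s\cM-s\chi^{\mathsf T}\chi/2}=\det(I+sW)^{-1/2}
 \exp\Bigl(\frac s2\E\cM^2-\frac{s^2}2b_{\cM}^{\mathsf T}(I+sW)^{-1}b_{\cM}\Bigr).
\end{equation}
If the coefficients of $\cM$ have bounded absolute sum, then $\E\cM^2$ and
$\norm{b_{\cM}}_2$ are $O(1)$, and the right side is analytic and bounded on
$\cD$. This applies to $\cL$ and to its bounded perturbations. Differentiating
with respect to the perturbation shows that, if $\cP$ has weight $t$, then
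$\E(e^{\cG}\cP)$ continues analytically to $\cD$ and is $O(t)$ there. Thus
Corollary~\ref{transfer} applies to~\eqref{prodA}.

Take $\cP=1$ first. In terms of $\partial=z\,d/dz$,
\[
 \cL=\sum_j\frac{\bigl((1-2\bar p_j)\partial\phi-\partial^2\phi\bigr)(x_j)}
 {2\sigma_j^2}.
\]
By~\eqref{cov}, $\E\bigl(\partial^a\phi(x_j)\,\partial^b\phi(x_k)\bigr)$ equals
$\Lambda_{jk}$, $\Lambda_{jk}(1-2p_{jk})$ or
$\Lambda_{jk}\bigl((1-2p_{jk})^2-2\Lambda_{jk}\bigr)$ when $a+b$ is $2$, $3$ or
$4$, respectively. Therefore
\[
 b_{\cL}=v,\qquad
 \E\cL^2=\sum_{j,k}\frac{\Lambda_{jk}(p_{jk}-\bar p_j)(p_{jk}-\bar p_k)}
 {\sigma_j^2\sigma_k^2}-\frac12\tr W^2 .
\]
So the continuation of $\E e^{\cG}$ takes the value $e^Q$ at $s=1$, and
$Q=O(1)$.

For general $\cP$, write the value at $s=1$ as $e^Q\av{\cP}$.
By~\eqref{gauss}, $\av{\,\cdot\,}$ obeys the usual rules for Gaussian moments,
with means and covariances
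\[
 \E(\cM\cL)-b_{\cM}^{\mathsf T}(I+W)^{-1}v
 \qquad\text{and}\qquad
 \E(\cM\cM')-b_{\cM}^{\mathsf T}(I+W)^{-1}b_{\cM'} .
\]
The coefficients of the first derivatives in $\cL$ have absolute sum
$O(\xmax)$. Hence, by the remark after~\eqref{cov}, each of
\[
 \E(\phi'(x_j)\cL),\quad \E(\phi'''(x_j)\cL),\quad
 \E(\phi'(x_j)\phi''(x_j)),\quad \norm v_2,\quad \norm{b_{\phi''(x_j)}}_2
\]
is $O(\xmax)$. It follows that the means of $\phi'(x_j)$ and $\phi'''(x_j)$ are
$O(\xmax)$, and so is the covariance of $\phi'(x_j)$ with $\phi''(x_j)$. Thus
$\av{B_{j,3}}=O(\xmax)$, and $\sum_jm_{j,3}\av{B_{j,3}}=O(\eps)$. We conclude
that $G_D(\dvec)/\widehat G=\gamma_De^Q(1+O(\eps))$. Since
$\eps\asymp\dmax/S$, the theorem is proved.\qed

\subsection{Proof of Corollary~\ref{universal}}

By~\eqref{sizes}, $\xmax^2\asymp\dmax^2/S=o(1)$. Let $t=\xmax^2$ if $D\ne1$,
and let $t=\xmax^2+1/X$ if $D=1$. Then $\sigma_j^2=x_jX(1+O(t))$ and
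$W_{jk}=\sqrt{\eps_j\eps_k}\,(1+O(t))$. So $W$ differs from an orthogonal
projection of rank one by a matrix whose trace and Frobenius norm are $O(t)$.
The first three terms of $Q$ therefore sum to $-\frac12\log2+\frac14+O(t)$.
Since $p_{jk}-\bar p_j=O(x_j\xmax)$, the last two terms are $O(\xmax^2)$. Now
apply Theorem~\ref{general}.\qed

\section{The regular case}\label{s:regular}

The formulae to be proved are unchanged by complementation, so we assume that
$\lambda=d/N\le\frac12$. The fitting vector has all its entries equal to some
$x\le1$. We take $C=1$ and $r=x$, and we write $\Lambda=\lambda(1-\lambda)$.

\subsection{Proof of the regular theorem (Theorem~\ref{regular})}

Here $x^2=\lambda/(1-\lambda)$. Put $u=\zeta(z)=(z-x)/(1+xz)$. Then
\[
 E_{jj}=\log(1+u^2),\qquad
 w_j(z)=(1+xz)^N\Bigl(\frac{1+u^2}{1+x^2}\Bigr)^{D/2}.
\]
Let $\mu$ be the measure of total mass~1 that is proportional to
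$(1+xz)^Nz^{-d}\,d\theta$ on $\abs z=x$. It satisfies the bound
in~\eqref{mubound}. Let $a_m=\int u^m\,d\mu$ for bounded $m$. We have
\[
 z\frac{du}{dz}=\frac{(u+x)(1-xu)}{1+x^2},\qquad
 \frac{Nxz}{1+xz}-d=\frac{Nxu}{1+x^2}.
\]
Integrating the $\theta$-derivative of $u^m(1+xz)^Nz^{-d}$ around the circle
gives the Krawtchouk recurrence
\begin{equation}\label{kraw}
 a_0=1,\qquad a_1=0,\qquad
 (N-m)\,a_{m+1}=-m\bigl(a_{m-1}+b\sqrt N\,a_m\bigr),
\end{equation}
where $b=(1-2\lambda)/\sqrt c$. Note that $c\ge\frac12$ and $b^2=1/c-4/N$. By
induction, for $m\ge2$, the quantity $N^{m/2}a_m$ is a polynomial in $b$ of
degree at most $m-2$. It has the same parity as $m$, and its coefficients are
convergent power series in $1/n$. In particular,
\[
 a_2=-\frac1{N-1},\qquad N^{3/2}a_3=2b+O(1/n),\qquad N^2a_4=3-6b^2+O(1/n).
\]
We also have $d\mu_j=(1+a_2)^{-D/2}(1+u^2)^{D/2}\,d\mu$, and
\begin{equation}\label{Ghatreg}
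 \widehat G=(1+a_2)^{nD/2}\binom Nd^{\!n}
 \bigl(\lambda^\lambda(1-\lambda)^{1-\lambda}\bigr)^{nN/2}.
\end{equation}

Now put $y_m=\sqrt s\,\sqrt{c_m}\,g_m$ and
\[
 \sum_{m\ge0}B_mu^m=(1+u^2)^{(D-s)/2}\exp\Bigl(\sum_{m\ge1}y_mu^m\Bigr).
\]
Let $\abs s\le1$ and $\norm g\le\log X$. We expand in powers of $u$, bounding
the remainder as in Lemma~\ref{moments}, now with $\eps_j=1/n$. This gives
\[
 (1+a_2)^{D/2}A_j(\sqrt s\,\phi)=\sum_{m\le R}a_mB_m
 +O\bigl((n^{-1/2}\log n)^{R+1}\bigr).
\]
Taking $n$th powers, we obtain to any fixed order
\begin{equation}\label{regexp}
 (1+a_2)^{nD/2}\prod_jA_j(\sqrt s\,\phi)
 =e^{-B_2}\exp\bigl(n^{-1/2}P_1+n^{-1}P_2+\cdots\bigr).
\end{equation}
Here each $P_i$ is a polynomial in $b$, $s$ and the $y_m$, with coefficients
depending only on $D$ and $i$. The first two are
\[
 P_1=2bB_3,\qquad P_2=(D-2)B_2+(3-6b^2)B_4-\tfrac12B_2^2 .
\]
By the properties of the $a_m$, each $P_i$ has degree at most $i$ in $b$. It is
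multiplied by $(-1)^i$ under $b\mapsto-b$, and also under
$y_m\mapsto(-1)^my_m$. The coefficient of $n^{-i/2}$ in the expansion of the
last exponential in~\eqref{regexp} inherits these three properties.

We have $B_2=\frac s2g_1^2+y_2+\frac{D-s}2$. So the expectation of $e^{-B_2}$
times any of these coefficients converges for $\Re s>-1$, and it is analytic
and bounded on $\cD$. Since $\sqrt n=O(X)$ and $X\le n$, we may apply
Corollary~\ref{transfer} with $\cG=-B_2$ and obtain an error $O(n^{-k_0})$. The
factor $(1+a_2)^{nD/2}\asymp1$ cancels between~\eqref{Ghatreg}
and~\eqref{regexp}.

Set $s=1$. Then $\E e^{-B_2}=2^{-1/2}e^{1/4-D/2}$, which together with
$\gamma_D=2$ gives the factor $\sqrt2$ and the value of $\Pi_{D,0}$. Write
$\av\cP=\E(e^{-B_2}\cP)/\E e^{-B_2}$. This functional is invariant under
$y_m\mapsto(-1)^my_m$, so the odd powers of $n^{-1/2}$ disappear. The
coefficient of $n^{-k}$ is a polynomial in $b^2$ of degree at most $k$. This
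form is preserved on taking the logarithm, and again on substituting
$b^2=1/c-4/N$. This proves the existence of the polynomials $\Pi_{D,k}$.

It remains to compute $\Pi_{D,1}$. Put $y=y_2+\frac{D-1}2$, so that
\begin{gather*}
 B_2=y+\tfrac12y_1^2,\qquad B_3=y_3+y_1y+\tfrac16y_1^3,\\
 B_4=y_4-\tfrac{D-1}4+y_1y_3+\tfrac12y^2+\tfrac12y_1^2y+\tfrac1{24}y_1^4 .
\end{gather*}
Under $\av{\,\cdot\,}$, the variables $y_1,y,y_3,y_4$ have the moments of
independent Gaussians with means $0,\frac D2,0,0$ and variances
$\frac12,-\frac12,\frac13,-\frac14$. This gives the following values.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
 &\av{B_2}&\av{B_2^2}&\av{B_3^2}&\av{B_4}\\\hline
 D=0&1/4&-5/16&13/96&1/32\\
 D=2&5/4&19/16&85/96&9/32
\end{array}
\]
In both cases the coefficient of $1/n$ is
$\av{P_2+\frac12P_1^2}=\frac{D-1}4+\frac{b^2}{12}$. Since $b^2=1/c+O(1/n)$, the
proof is complete.\qed

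\subsection{The conjecture of Isaev and McKay}\label{ss:IM}

Let $D=0$. It is proved in~\cite{IM} that there are polynomials $p_j$ for which
the exponent in Theorem~\ref{regular} has the asymptotic expansion
$\sum_{j\ge1}p_j(\Lambda)\Lambda^{-j}n^{1-j}$ when
$\min\{d,n-d-1\}\ge n^\sigma$. The conjecture recorded
in~\cite[Section~2.3]{Isaev} is that the first seven terms give an error
$O\bigl(d^{-3}(n-d)^{-3}n^{-1}\bigr)=O(\Lambda^{-3}n^{-7})$ for all
$1\le d\le n-2$.

To prove this, take $k_0=7$ in Theorem~\ref{regular}, substitute
$c=\Lambda(n-1)$, and expand in powers of $1/n$. Only terms
$\Lambda^{-a}n^{-i}$ with $i\ge2a$ occur. Since $\Lambda n\ge\frac12$, those
with $i\ge7$ sum to $O(\Lambda^{-3}n^{-7})$. Those with $i\le6$ agree with the
seven terms of~\cite{IM}, because asymptotic expansions are unique at each
fixed rational $\lambda$.

\subsection{Proof of Corollary~\ref{regular1}}

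Let $D=1$, $x_0=\sqrt{\lambda/(1-\lambda)}$ and $q=x_0/(1+x_0)$, and write
$x=x_0e^t$. Note that $X\asymp\sqrt{nd}$. The fitting equation is
\[
 (n-1)\frac{x^2}{1+x^2}+\frac x{1+x}=d .
\]
At $t=0$, the left side exceeds $d$ by $q-\lambda=O(x_0)$. Its derivative in
$t$ is $2n\Lambda(1+O(\abs t+1/X))$ for bounded $t$. Hence
\[
 t=\frac{\lambda-q}{2n\Lambda}\bigl(1+O(1/X)\bigr)=O(1/X).
\]
The matrix $W$ has rank one and trace $1+O(1/X)$, and
$p_{jk}-\bar p_j=O(x/X)$. So $Q=\frac14-\frac12\log2+O(1/X)$.

Directly from its definition, $\widehat G=\binom nd^ne^{\Phi(t)}$, where
\[
 \Phi(t)=-\binom n2\log(1+x^2)+nd\log x+n\log(1-\lambda+\lambda/x).
\]
We calculate that
\[
 e^{\Phi(0)}=\bigl(\lambda^\lambda(1-\lambda)^{1-\lambda}\bigr)^{n^2/2}
 \bigl(\sqrt\lambda+\sqrt{1-\lambda}\,\bigr)^n,\qquad\Phi'(0)=n(\lambda-q),
\]
and that $\Phi''=-2n^2\Lambda(1+O(1/X))$ between $0$ and $t$. Therefore
\[
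 \frac14+\Phi(t)-\Phi(0)=\frac14+\frac{(\lambda-q)^2}{4\Lambda}+O(1/X)
 =\frac1{2+4\sqrt\Lambda}+O(1/X),
\]
and the result follows from Theorem~\ref{general}.\qed

\section{Sequences with very large degrees}\label{s:open}

Theorem~\ref{general} does not apply when both $\xmax$ and $1/\min_jx_j$ are
unbounded. In particular, it does not contain the results of~\cite{GW} on
heavy-tailed sequences with $\dmax/\sqrt S\to\infty$. For such sequences the
expansion~\eqref{Esmall} can diverge at a pair consisting of a small vertex and
a vertex of very large degree. It is natural to ask whether the formula remains
asymptotically correct when the vertices with $x_j>C$ carry only a small
proportion of the total degree. We have not proved this. We have also not
extended the results of~\cite{GM} on the distribution of the trace.

\end{document}
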